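\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\title{On the conjugacy problem for distal minimal homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\mc}{\mathcal}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\begin{abstract}
We prove that topological conjugacy of distal minimal compact metric $\Z$-flows is not a complete orbit equivalence relation, in contrast to conjugacy of all minimal flows.
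The proof rests on a structure theorem for joinings of distal flows with connected fibres.
Examples of height at most three show that the problem is nevertheless strictly more complex than isomorphism of countable graphs.
\end{abstract}

\maketitle

\section{Introduction}

Equicontinuous minimal flows are classified by their eigenvalues, and Furstenberg \cite{Fu} showed that every distal minimal flow is built from a point by a transfinite tower of isometric extensions.
It is natural to ask how far this structure helps to classify distal flows.
Borel reducibility makes the question precise (cf.\ \cite{Fo}).
Beleznay and Foreman \cite{BF} proved that the \emph{class} of distal minimal flows is not Borel.
For \emph{conjugacy} of general minimal flows, it is known that the relation is not Borel \cite{De} and not classifiable by countable structures \cite{LiP}, the latter even on the torus \cite{Pe}.
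Recently Dai, Deng, Shi, Wu, and Yang proved that conjugacy of Cantor minimal flows is bireducible with graph isomorphism \cite{D1}, and that conjugacy of all minimal flows is a complete orbit equivalence relation \cite{D2}, as Sabok had conjectured.
These theorems do not locate the distal case; for instance, a distal minimal Cantor flow is an odometer.
We show that the distal case has neither of these two degrees, but lies strictly between them.

Our method comes from Greschonig's study \cite{Gr} of real cocycles over distal flows.
There one climbs the normal Furstenberg tower, passes to a group extension at each step, and controls a real cocycle by combining the connectedness of the fibres with averaging over them.
We apply this scheme to the holonomy of a joining.

A \emph{flow} is a compact metric space with a homeomorphism, usually denoted by $T$.
Flows are coded as closed invariant subsets of the shift on $\Omega_0=([0,1]^\N)^\Z$, and the space $\mc K(\Omega)$ of compact subsets of a space $\Omega$ carries the Hausdorff metric.
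A Borel map $\varphi$ \emph{reduces} an equivalence relation $E$ to $F$ if $xEy\Leftrightarrow\varphi(x)F\varphi(y)$.
A reduction to conjugacy of distal minimal flows is thus a Borel map into $\mc K(\Omega_0)$ whose values are distal and minimal.
A relation is \emph{classifiable by countable structures} if it reduces to isomorphism of countable graphs.
A \emph{complete orbit equivalence relation} is the orbit relation of a Borel action of a Polish group to which all such relations reduce, or any relation bireducible with it.
``Generic'' means ``outside a meagre set''.
We use standard facts on Borel sets, analytic sets, and category from \cite{Ke}.

We begin with the lower bounds, which come from Rokhlin extensions in the sense of \cite{Gr}, with several real cocycles driving the translations of a torus.
For a real function $f$ on a flow $(Z,S)$ and $n\geq 1$ we put $f(n,z)=\sum_{k<n}f(S^kz)$ and
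\[
\omega_f(n)=\max_z f(n,z)-\min_z f(n,z).
\]
We write $\T=\R/\Z$.

\begin{lemma}\label{lem:torus}
Let $(Z,S)$ be a connected distal minimal flow on which every continuous map to $\T$ is homotopic to an eigenfunction.
Let $\Lambda$ be a countable free Abelian group, and let $v\mapsto f_v\in C(Z,\R)$ be a homomorphism with $\omega_{f_v}$ unbounded for $v\neq 0$.
Then
\[
T(z,\zeta)=\big(Sz,\ v\mapsto\zeta(v)+f_v(z)\big)
\]
is distal and minimal on $Z\times\operatorname{Hom}(\Lambda,\T)$.
If the flows defined by $(\Lambda,f)$ and $(\Lambda',f')$ are conjugate, then there is an isomorphism $\theta:\Lambda\to\Lambda'$ such that $\omega_{f_v}-\omega_{f'_{\theta v}}$ is bounded for every $v$.
\end{lemma}

\begin{proof}
A compact group extension of a distal flow is distal.
If it is not minimal, the stabiliser of a minimal subset is annihilated by some $v\neq0$.
On that subset $\zeta(v)$ is a continuous function $\psi(z)$, and $f_v=\psi\circ S-\psi$ modulo $1$.
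Now $\psi$ is the sum of an eigenfunction and a real function $b$.
Hence $f_v-(b\circ S-b)$ is constant and $\omega_{f_v}$ is bounded, a contradiction.

By the K\"unneth formula for $\check H^1$, every continuous $\T$-valued function on the extension has the form $\psi=\lambda(z)+\zeta(v)+b(z,\zeta)$, with an eigenfunction $\lambda$, a real function $b$, and a unique $v=v(\psi)\in\Lambda$.
The function $\psi\circ T-\psi$ has a real lift $h$, unique up to a constant, and $\omega_h-\omega_{f_v}$ is bounded.
Composition with a conjugacy preserves $\omega_h$.
It therefore preserves the kernel of the surjection $\psi\mapsto v(\psi)$, and it induces the required isomorphism.
\end{proof}

The first example is a topological counterpart of Hjorth's result \cite{Hj2} on measure-distal transformations.

\begin{example}\label{ex:sum}
Choose inductively numbers $0<\alpha_k\leq 2^{-k}$, rationally independent together with $1$, and integers $N_m$, such that $\{n(\alpha_1,\dots,\alpha_m):1\leq n\leq N_m\}$ is $1/m$-dense in $\T^m$ and $\alpha_k\leq 2^{-k}/N_m$ for $k>m$.
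Let $S$ be the rotation of $\T^\N$ by $(\alpha_k)$.
For $t\in[1,2]^\N$ put
\[
f^t(z)=\sum_k t_k\big(\cos2\pi(z_k+\alpha_k)-\cos 2\pi z_k\big).
\]
Then $\omega_{f^t}(n)=2\sum_k t_k|e^{2\pi in\alpha_k}-1|$.
Given $I\subset\{1,\dots,m\}$, take $n\leq N_m$ with $n\alpha_k$ within $1/m$ of $1/2$ for $k\in I$, and within $1/m$ of $0$ for the other $k\leq m$.
This gives $\omega_{f^t}(n)=4\sum_{k\in I}t_k+O(1)$, uniformly in $t$ and $I$.

By Lemma \ref{lem:torus} with $\Lambda=\Z$, the circle extension by $f^t$ is distal and minimal, and conjugacy of the extensions for $t$ and $t'$ implies $t-t'\in\ell^1$.
Conversely, if $t-t'\in\ell^1$, then $f^t-f^{t'}$ is a coboundary and the extensions are conjugate.
Taking $t_k=1+\mathbf 1_A(k)/k$ for $A\subset\N$, we have reduced the relation $\sum_{k\in A\triangle B}1/k<\infty$ to conjugacy of distal minimal flows.
By turbulence, this relation is not classifiable by countable structures \cite{Hj1}.
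\end{example}

The second example imitates infinite permutations inside a product of compact groups.
Related devices with finite groups appear in \cite{LU} and \cite{D2}.

\begin{example}\label{ex:graph}
Fix an irrational $\alpha$.
By \cite[Theorem 1]{GW}, a generic element of the closure of the coboundaries in $C(\T,SU(k))$ gives a minimal group extension of the rotation by $\alpha$.
For each $k\geq2$ choose such a cocycle $c_k$ with $\|c_k-1\|\leq2^{-k}$.
On $Z=\T\times\prod_{k\geq 2}SU(k)$ put
\[
S(s,g)=\big(s+\alpha,(c_k(s)g_k)_k\big).
\]
The stabiliser of a minimal subset is a closed subgroup projecting onto each $SU(k)$.
The Lie algebras of these groups are simple and pairwise non-isomorphic, so the stabiliser is the whole product and $S$ is minimal.
The groups $SU(k)$ are simply connected, so $Z$ satisfies the hypothesis of Lemma \ref{lem:torus}.

Let $\Z^{(\N)}$ be the group of finitely supported integer sequences, with the Euclidean norm and the standard basis $(e_i)$.
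Let $v^{[k]}\in\mathbb C^k$ consist of the first $k$ entries of $v$, and put
\[
u_{k,v}(s,g)=k\operatorname{Re}\langle g_kv^{[k]},e_1\rangle,\qquad
f_v=\sum_k(u_{k,v}\circ S-u_{k,v}).
\]
The series converges uniformly.
The group $SU(k)$ is transitive on spheres, and $\|v^{[k]}\|=\|v\|$ for large $k$.
Hence, for each fixed $v$,
\[
\omega_{f_v}(n)=\|v\|\,w(n)+O(1),\qquad w(n)=2\max_s\sum_k k\,\|(c_k(n,s)^*-1)e_1\|,
\]
where $c_k(n,s)$ is the iterated cocycle.
Minimality shows that $w$ is unbounded.
By Lemma \ref{lem:torus}, every subgroup $\Lambda\subset\Z^{(\N)}$ defines a distal minimal flow $X_\Lambda$, and conjugate flows come from isometrically isomorphic groups.

Conversely, let $\theta$ be a permutation of the basis.
Choose $\sigma_k\in SU(k)$ with $\sigma_ke_i=\theta e_i$ whenever both $e_i$ and $\theta e_i$ are among $e_1,\dots,e_{k-1}$.
The sum
\[
b_v(s,g)=\sum_k\big(u_{k,\theta v}(s,g\sigma^{-1})-u_{k,v}(s,g)\big)
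\]
has finitely many non-zero terms and is additive in $v$.
We have $f_{\theta v}(s,g\sigma^{-1})=(f_v+b_v\circ S-b_v)(s,g)$.
Thus $(s,g,\zeta)\mapsto(s,g\sigma^{-1},\zeta')$ with $\zeta'(\theta v)=\zeta(v)+b_v(s,g)$ is a conjugacy from $X_\Lambda$ to $X_{\theta\Lambda}$.

Now relabel the basis by $\N\sqcup[\N]^2$.
For a graph $\Gamma$ on $\N$, let $\Lambda(\Gamma)$ be generated by the vectors $3e_i$ for $i\in\N$ and $e_i+e_j+4e_{ij}$ for the edges $ij$.
Its vectors of norm $3$ are exactly the $\pm3e_i$.
Distinct vertices $i,j$ are adjacent if and only if some $v\in\Lambda(\Gamma)$ satisfies $\|v\|^2=18$ and $|\langle v,3e_i\rangle|=|\langle v,3e_j\rangle|=3$.
Indeed, such a $v$ involves exactly one edge generator, and reduction modulo $3$ shows that its ends are $i$ and $j$.
So the normed group $\Lambda(\Gamma)$ determines $\Gamma$ up to isomorphism.
Finally, $X_{\Lambda(\Gamma)}$ is obtained from the flow of the complete graph by forgetting the coordinates of the non-edges, so it depends on $\Gamma$ in a Borel way.
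Hence graph isomorphism reduces to conjugacy of distal minimal flows.
\end{example}

We turn to the group action which distal flows cannot classify.

\begin{defi}
Let $G$ be the Polish group of surjective isometries of the metric space $\ell^1=\ell^1(\N,\R)$, with the topology of pointwise convergence.
Let $P$ be the compact metrisable space of all sequences of $1$-Lipschitz functions $\ell^1\to[0,1]$, with pointwise convergence of each term.
The group $G$ acts continuously on $P$ by $xg=x\circ g$.
For $m\geq 1$, $t\in\R$, and $r>0$ we put
\begin{gather*}
\iota_{m,t}(a)=(a_1,\dots,a_m,t,a_{m+1},\dots),\qquad x^{m,t}=x\circ\iota_{m,t},\\
D_r=\{(y,y')\in P\times P:\|y-y'\|_\infty\leq r\}.
\end{gather*}
Note that $D_1=P\times P$.
\end{defi}

\begin{lemma}\label{lem:open}
For every finite set $I\subset\R$, the map $x\mapsto(x^{m,t})_{t\in I}$ is continuous and open from $P$ onto
\[
\{(y_t)\in P^I:\|y_s-y_t\|_\infty\leq|s-t|\text{ for all }s,t\in I\}.
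\]
Every $G$-orbit in $P$ is meagre.
\end{lemma}

\begin{proof}
Let $N=\bigcup_{t\in I}\iota_{m,t}(\ell^1)$ or $N=\{0\}$.
We show that restriction to $N$ is open and onto; it suffices to consider one term of the sequence.
For every $a\in\ell^1$ there is a finite set $N_a\subset N$ with
\[
\|a-a'\|=\min_{p\in N_a}(\|a-p\|+\|p-a'\|)\quad\text{for all }a'\in N.
\]
Let $x:\ell^1\to[0,1]$ and $y:N\to[0,1]$ be $1$-Lipschitz.
Let $y^-$ and $y^+$ be the least and the greatest $1$-Lipschitz extension of $y$ with values in $[0,1]$.
Then $x'=\max(y^-,\min(x,y^+))$ is such an extension too.
If $|x-y|\leq\varepsilon$ on $N_a$, then $y^-(a)-\varepsilon\leq x(a)\leq y^+(a)+\varepsilon$, so $|x'(a)-x(a)|\leq\varepsilon$.
This proves the first assertion, and also that $x\mapsto x(0)\in[0,1]^\N$ is open.

The latter map sends the orbit of $x$ into $x(\ell^1)$.
This set is covered by countably many closed $\|\cdot\|_\infty$-balls of radius $1/4$, each of which is nowhere dense in the product topology.
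\end{proof}

\begin{lemma}\label{lem:chain}
Let $F_i:P\to[0,1]^\N$, $i\in\N$, be Baire measurable.
There is a closed separable set $\Sigma\subset\ell^\infty$ such that, for all $i,j,q\geq1$ and generic $(y,y')\in D_{1/(2q)}$,
\begin{equation}\label{eq:chain}
\dist(F_i(y),\Sigma)\leq2q\,\|F_i(y)-F_j(y')\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
For each $i$, each basic open $O\subset P$, and each rational $\rho$, choose, if possible, a point $s\in\ell^\infty$ with $\|F_i-s\|_\infty\leq\rho$ generically on $O$.
Let $\Sigma$ be the closure of the set of chosen points.

Fix $i,j,q$ and a rational $\delta>0$, and put $r=1/(2q)$.
The set of $(y,y')\in D_r$ with $\|F_i(y)-F_j(y')\|_\infty\leq\delta$ differs by a meagre set from an open set $W\subset D_r$.
Let $\mc W$ be the open set of $x\in P$ such that $(x^{1,kr},x^{1,lr})\in W$ whenever $0\leq k,l\leq2q$, $k$ is even, and $|k-l|=1$.
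By Lemma \ref{lem:open} and the triangle inequality, a generic $x\in\mc W$ satisfies
\[
\|F_i(x^{1,0})-F_i(x^{1,1})\|_\infty\leq2q\delta .
\]

Let $(y,y')\in W$.
Some $x\in\mc W$ has $x^{1,kr}$ alternately equal to $y$ and $y'$.
The image of $\mc W$ under the open map $x\mapsto(x^{1,0},x^{1,1})$ therefore contains a basic neighbourhood $O\times O$ of $(y,y)$.
It follows that $\|F_i(y_1)-F_i(y_2)\|_\infty\leq2q\delta$ for generic $(y_1,y_2)\in O\times O$.
By the Kuratowski--Ulam theorem, $\dist(F_i,\Sigma)\leq2q\delta$ generically on $O$.
Countably many such sets $O$ cover the first projection of $W$, so $\dist(F_i(y),\Sigma)\leq 2q\delta$ for generic $(y,y')\in W$.
Letting $\delta$ vary gives (\ref{eq:chain}).
\end{proof}

We can now state the result.

\begin{mainthm}
Let $x\mapsto X^x$ be a Borel map from $P$ to the distal minimal flows such that $X^{xg}$ is conjugate to $X^x$ for all $x\in P$ and $g\in G$.
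Then all the flows $X^x$ with $x$ in some non-meagre set are conjugate.
In particular, the orbit relation of $G$ on $P$ is not Borel reducible to conjugacy of distal minimal flows.
\end{mainthm}

\begin{cor*}
In the order of Borel reducibility, conjugacy of distal minimal flows lies strictly above isomorphism of countable graphs and strictly below the complete orbit equivalence relation.
The same holds for distal minimal flows of height at most $\eta$, for each countable ordinal $\eta\geq3$.
\end{cor*}

\begin{remarks}
No bound on the height of the flows $X^x$ is assumed, and there is no restriction on their isometric extensions or invariant measures.
Together with \cite{D2}, the theorem shows that distal minimal flows cannot serve as Borel complete invariants for minimal flows.
We do not identify the degree of distal conjugacy with any previously studied degree.

The category arguments below follow Hjorth's orbit continuity method \cite{Hj1} and the use of Becker's embeddings \cite{Be} by Lupini and Panagiotopoulos \cite{LuP}.
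Their obstructions, and that of \cite{AP}, concern actions of non-Archimedean groups or of groups with a complete left invariant metric.
The two examples put distal conjugacy beyond both classes.
Our additional ingredient is Proposition \ref{prop:join}.
\end{remarks}

The next section develops the necessary structure theory and ends with the proofs of the Main Theorem and the Corollary.

\section{Joinings and conjugacy of distal minimal flows}

We first collect the classical results that we need.
A factor map is \emph{monotone} if its fibres are connected.
Compositions of monotone factor maps are monotone.

\begin{fact}\label{fact:ext}
Let $\pi:X\to Y$ be a factor map of distal minimal flows.
\begin{enumerate}
\item The map $\pi$ is open \cite{Fu}. There is a weak-* continuous family of probability measures $\mu_y$ on the fibres $\pi^{-1}(y)$ with $T\mu_y=\mu_{Ty}$ \cite{Gl1}.
\item If $\pi$ is isometric, then $X=\tilde X/L$ for a minimal extension $\tilde X$ of $Y$ by a compact metric group $K$ and a closed subgroup $L\subset K$ (cf.\ \cite{dV}).
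\item Let $R\subset X\times X$ be the relation defined by $\pi$. The largest isometric extension of $Y$ in $X$ is $X/R'$, where
\[
R'=\bigcap_{k\geq1}\overline{\bigcup_{n\in\Z}(T\times T)^n\{(z,z')\in R:d(z,z')\leq1/k\}}
\]
(cf.\ \cite{dV}). The map $X\to X/R'$ is monotone (\cite{MW}; cf.\ \cite[Proposition 2.5]{Gr}).
\end{enumerate}
\end{fact}

For a distal minimal flow $X$ put $R_0=X\times X$ and $R_{\xi+1}=R_\xi'$, and take intersections at limit ordinals.
The flows $X_\xi=X/R_\xi$ form the \emph{normal tower} of $X$.
By Furstenberg's theorem, $R_{\xi+1}=R_\xi$ only if $R_\xi$ is the diagonal.
The first such $\xi$ is countable and is called the \emph{height} of $X$.
The maps $X\to X_\xi$ with $\xi\geq1$ are monotone, by Fact \ref{fact:ext} and because decreasing intersections of continua are connected.

Let $\mc E$ be the enveloping group of the universal distal minimal $\Z$-flow.
It acts on every distal flow, compatibly with products and factor maps, and $\mc Ez$ is the orbit closure of $z$.
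Its elements map the fibres of an isometric extension isometrically onto fibres.
The following is the standard description of the canonical tower by the derived series of $\mc E$ in the $\tau$-topology (\cite{EGS}; \cite[Chapter X]{Gl2}).

\begin{fact}\label{fact:ellis}
There are normal subgroups $\mc E_\xi\subset\mc E$ such that, in every distal minimal flow, the $R_\xi$-class of every point $z$ is $\mc E_\xi z$.
\end{fact}

\begin{defi}
A distal minimal flow $X$ is \emph{principal} if each step $X_{\xi+1}\to X_\xi$ of its normal tower is a compact group extension.
A minimal set $J\subset A\times B$ in a product of minimal flows is \emph{rectangular} if
\[
(a,b),\ (a',b),\ (a',b')\in J\quad\Longrightarrow\quad(a,b')\in J .
\]
\end{defi}

If $J$ is rectangular, then having a common $J$-partner is a closed invariant equivalence relation on $A$.
The quotient $C$ is a common factor of $A$ and $B$, and $J$ is the fibre product $A\times_CB$.

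The next lemma is where connectedness and averaging are combined.

\begin{lemma}\label{lem:bi}
Let $A\to C$ and $B\to C$ be monotone factor maps of distal minimal flows, and suppose that $A\times_CB$ is minimal.
Let $\kappa$ be a continuous invariant map from $A\times_CA\times_CB\times_CB$ to a compact Abelian group with
\begin{equation}\label{eq:bi}
\begin{aligned}
\kappa(a,a'';b,b')&=\kappa(a,a';b,b')+\kappa(a',a'';b,b'),\\
\kappa(a,a';b,b'')&=\kappa(a,a';b,b')+\kappa(a,a';b',b'').
\end{aligned}
\end{equation}
Then $\kappa=0$.
\end{lemma}

\begin{proof}
After applying a character we may assume that the group is $\T$.
Let $A_c$ and $B_c$ be the fibres over $c\in C$, and fix $a'\in A_c$ and $b'\in B_c$.
The set of $b\in B_c$ for which $\kappa(\cdot,a';b,b')$ has a continuous real lift on $A_c$ is open and closed.
It contains $b'$, so it is all of $B_c$.
Since $A_c$ is connected, there is a unique lift $\theta(\cdot,a';b,b')$ vanishing at $a'$.
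By uniqueness, $\theta$ is invariant and satisfies (\ref{eq:bi}).

The function $\theta$ is jointly continuous.
Indeed, by Tietze's theorem the lift on $A_c\times\{(a',b,b')\}$ extends to a continuous lift $\tilde\theta$ of $\kappa$ on a neighbourhood of this set.
By compactness, this neighbourhood contains the corresponding sets for all nearby triples, and on them
\[
\theta(a,a';b,b')=\tilde\theta(a,a';b,b')-\tilde\theta(a',a';b,b').
\]

Take measures $\mu_c$ on $A_c$ and $\nu_c$ on $B_c$ as in Fact \ref{fact:ext}, and put
\[
h(a,b)=\iint\theta(a,a'';b,b'')\,d\mu_c(a'')\,d\nu_c(b'').
\]
This function is continuous and invariant on the minimal flow $A\times_CB$, hence constant.
By (\ref{eq:bi}),
\[
\theta(a,a';b,b')=h(a,b)-h(a',b)-h(a,b')+h(a',b')=0. \qedhere
\]
\end{proof}

\begin{proposition}\label{prop:join}
Let $A$ and $B$ be principal distal minimal flows.
Every minimal set $J\subset A\times B$ whose projections to $A$ and to $B$ are monotone is rectangular.
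\end{proposition}

\begin{proof}
Let $J^\xi$ be the image of $J$ in $A_\xi\times B_\xi$.
We prove by transfinite induction that $J^\xi$ is rectangular.
This is trivial for $\xi=0$, and the property passes to inverse limits.
Suppose that $J^\xi=A_\xi\times_CB_\xi$.
If $\xi\geq1$, every fibre of $A_\xi\to C$ is the image of a fibre of the monotone map $J\to B\to B_\xi$.
Hence $A_\xi\to C$ is monotone, and likewise $B_\xi\to C$.
For $\xi=0$ these flows are single points.

Let $K_A$ and $K_B$ be the groups of the extensions $A_{\xi+1}\to A_\xi$ and $B_{\xi+1}\to B_\xi$, acting on the right.
The fibres of $J^{\xi+1}\to J^\xi$ are orbits of the stabiliser $M\subset K_A\times K_B$ of the minimal set $J^{\xi+1}$.
The group $\mc E_\xi$ fixes $J^\xi$ pointwise and is transitive on each fibre of either extension.
Thus $M$ projects onto both $K_A$ and $K_B$.

By Goursat's lemma, $N_A=\{k:(k,1)\in M\}$ and $N_B=\{k:(1,k)\in M\}$ are normal, and $M$ identifies $K_A/N_A$ and $K_B/N_B$ with a single group $K$.
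Put $A'=A_{\xi+1}/N_A$ and $B'=B_{\xi+1}/N_B$.
The set $J^{\xi+1}$ is the full preimage of its image $J'\subset A'\times B'$, so it suffices to show that $J'$ is rectangular.

Over each $(a,b)\in J^\xi$, the set $J'$ is the graph of a $K$-equivariant bijection $\beta_{ab}:A'_a\to B'_b$ between the fibres.
For $a,a',b,b'$ over the same point of $C$ consider the holonomy
\[
H=\beta_{ab'}^{-1}\,\beta_{a'b'}\,\beta_{a'b}^{-1}\,\beta_{ab}:A'_a\longrightarrow A'_a .
\]
It commutes with $K$.
It also commutes with $\mc E_\xi$, which preserves $J'$ and fixes the four base points.
Fix $z\in A'_a$ and write $Hz=z\kappa$.
For $k\in K$ choose $p\in\mc E_\xi$ with $pz=zk$.
Then
\[
z\kappa k=H(zk)=H(pz)=p(z\kappa)=zk\kappa .
\]
So $\kappa=\kappa(a,a';b,b')$ lies in the centre of $K$ and does not depend on $z$.
The map $\kappa$ is invariant, and it is continuous because its graph is closed.
Moreover, $\kappa$ is the central element by which $\beta_{a'b'}\beta_{a'b}^{-1}$ differs from $\beta_{ab'}\beta_{ab}^{-1}$, and also the one by which $\beta_{a'b}^{-1}\beta_{ab}$ differs from $\beta_{a'b'}^{-1}\beta_{ab'}$.
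This gives the two identities (\ref{eq:bi}).
By Lemma \ref{lem:bi} every holonomy is trivial, which means that $J'$ is rectangular.
\end{proof}

The flows have to be principal here: in a minimal $SO(3)$-extension, the pairs of unit vectors at a fixed small angle form a non-rectangular joining with connected fibres.
We therefore pass to a principal extension which depends only on the conjugacy class.

\begin{proposition}\label{prop:hull}
Let $\eta$ be a countable ordinal.
There are a flow $\Omega$, a factor map $\pi:\Omega\to\Omega_0$, and a Borel map $X\mapsto\hat X\subset\Omega$, defined on the distal minimal flows of height at most $\eta$, such that $\hat X$ is a principal distal minimal flow and $\pi(\hat X)=X$.
Every conjugacy $X\to Y$ lifts to a conjugacy $\hat X\to\hat Y$.
\end{proposition}

\begin{proof}
A \emph{frame} at $z\in X$ consists of $z$ and, for each $\xi<\eta$, a dense sequence $(w_{\xi,j})_j$ in the fibre of $X_{\xi+1}\to X_\xi$ over the image of $z$.
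Let
\[
X^+\subset X\times\prod_{\xi<\eta}X_{\xi+1}^\N
\]
be the orbit closure of a frame.
It is a distal minimal extension of $X$, and by Fact \ref{fact:ellis} it has height at most $\eta$.
Since $\mc E$ acts by isometries between fibres, every point of $X^+$ is a frame.
For the same reason, the stabiliser in $\mc E$ of a frame at $z$ consists of the elements which fix $z$ and fix all these fibres pointwise.
It does not depend on the dense sequences.

Let $\phi:X\to Y$ be a conjugacy.
Take frames $w\in X^+$ at $z$ and $w'\in Y^+$ at $\phi(z)$.
They have the same stabiliser, so the closed set $\mc E(w,w')$ is the graph of a conjugacy lifting $\phi$.
Now put $X^{(0)}=X$, $X^{(n+1)}=(X^{(n)})^+$, and $\hat X=\varprojlim X^{(n)}$.
Conjugacies lift successively to $\hat X$.

We show that $\hat X$ is principal.
By Fact \ref{fact:ellis} the $\mc E_{\xi+1}$-orbits in $\hat X$ are closed, and they project onto those in each $X^{(n)}$.
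Hence the natural maps $\hat X_{\xi+1}\to X^{(n)}_{\xi+1}$ separate points.
Suppose that $p\in\mc E$ fixes $y\in\hat X_{\xi+1}$.
The coordinates $w_{\xi,j}$ of $X^{(n+1)}$ are factor maps $\hat X\to X^{(n)}_{\xi+1}$, so they factor through $\hat X_{\xi+1}$.
Thus $p$ fixes a dense subset, and hence every point, of the fibre of $X^{(n)}_{\xi+1}\to X^{(n)}_\xi$ containing the image of $y$.
As $n$ is arbitrary, $p$ fixes pointwise the fibre of $\hat X_{\xi+1}\to\hat X_\xi$ through $y$.
In the notation of Fact \ref{fact:ext}(2), this says that $L$ acts trivially on $K/L$.
So $L$ is normal and the extension is a group extension.

The formula for $R'$ shows inductively that $R_\xi$ is a Borel function of $X$ for each countable $\xi$.
Since $X\to X_{\xi+1}$ is open, we may identify $X_{\xi+1}$ with the set of its fibres in $\mc K(\Omega_0)$.
The Kuratowski--Ryll-Nardzewski theorem gives a Borel choice of a frame.
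Thus $X^+$ is a Borel function of $X$ with values in the subflows of $\Omega_0\times\mc K(\Omega_0)^{\eta\times\N}$.
We repeat this at each stage and let $\Omega$ be the inverse limit of the ambient flows.
\end{proof}

From now on $x\mapsto X^x$ is a map as in the Main Theorem.
For each basic open $V\subset\Omega_0^2$, the Borel sets $\{x:R_\xi(X^x)\cap V\neq\emptyset\}$ decrease with $\xi<\omega_1$.
By the countable chain condition they are eventually constant modulo meagre sets.
Hence, for some countable $\eta$, we have $R_\eta(X^x)=R_{\eta+1}(X^x)$ generically.
The invariant Borel set $P_0$ on which the height is at most $\eta$ is therefore comeagre.

For $x\in P_0$ let $Y^x\subset\Omega$ be the principal extension of $X^x$ from Proposition \ref{prop:hull}.
Let $\Iso(x,y)$ be the set of conjugacies $Y^x\to Y^y$ which lift a conjugacy $X^x\to X^y$.
This is a Borel condition on $x$, $y$, and the graph of the map, and $\Iso(x,xg)$ is never empty.
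We embed $\Omega$ in a convex Hilbert cube $Q\subset\ell^2$ of diameter at most $1$, and write $\id$ for the inclusion maps into $Q$.
Maps into $Q$ are compared in the uniform norm.
The formula
\[
\Delta(x,y)=\inf\{\|\Phi-\id\|:\Phi\in\Iso(x,y)\}
\]
defines a pseudometric on each orbit in $P_0$.
For rational $\varepsilon>0$, and $U$ in a countable base of open neighbourhoods of $1\in G$, put
\[
P(\varepsilon,U)=\{x\in P_0:\Delta(x,xg)<\varepsilon\text{ for generic }g\in U\}.
\]
These sets are analytic, because category quantifiers preserve analyticity \cite[29.22]{Ke}.

\begin{lemma}\label{lem:cont}
For each $\varepsilon$ the set $\bigcup_UP(\varepsilon,U)$ is comeagre.
If $g\in U$ and both $x$ and $xg$ lie in $P(\varepsilon,U)$, then $\Delta(x,xg)<2\varepsilon$.
\end{lemma}

\begin{proof}
Fix $x\in P_0$ and cover $C(Y^x,Q)$ by countably many open sets $V_i$ of diameter less than $\varepsilon$.
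The analytic sets $G_i=\{g:\Iso(x,xg)\cap V_i\neq\emptyset\}$ cover $G$, and $\Delta(xg,xg')<\varepsilon$ for $g,g'\in G_i$.
A generic $g$ belongs to some $G_i$ which is comeagre in a neighbourhood $gU$, and then $xg\in P(\varepsilon,U)$.
The Kuratowski--Ulam theorem gives the first assertion.
For the second, compare both points with $xg'$ for a generic $g'\in U\cap gU$.
\end{proof}

We next record how well a map $u\in C(Y^x,Q)$ can be approximated by conjugacies.
For a non-empty basic open set $O\subset P$, let $\tau_O(x,u)$ be the infimum, truncated at $1$, of those $r>0$ for which
\[
\{g\in G:xg\in O\text{ and }\|\Phi-u\|<r\text{ for some }\Phi\in\Iso(x,xg)\}
\]
is non-meagre.
We regard $\tau(x,u)=(\tau_O(x,u))_O$ as a point of $\ell^\infty$.
For a $1$-Lipschitz function $\gamma:Q^3\to\R$ we also put
\[
\Pi_\gamma(x,u)=\inf_{w\in C(Y^x,Q)}\ \max_{z\in Y^x}\gamma\big(u(z),w(z),w(Tz)\big).
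\]
Each of the functions $\Pi=\tau_O$ and $\Pi=\Pi_\gamma$ is $1$-Lipschitz in $u$ and satisfies
\begin{equation}\label{eq:inv}
\Pi(x,u\circ\Phi)=\Pi(xg,u)\quad\text{for }\Phi\in\Iso(x,xg),\ u\in C(Y^{xg},Q).
\end{equation}
For fixed $u\in C(\Omega,Q)$, the function $x\mapsto\Pi(x,u)$ is Baire measurable, since its strict sublevel sets are analytic.

We fix a comeagre set $P_1\subset\bigcap_\varepsilon\bigcup_UP(\varepsilon,U)$ on which the following maps are continuous: $x\mapsto Y^x$, the indicator functions of the sets $P(\varepsilon,U)$, and all the functions $\tau_O(\cdot,u)$ and $\Pi_\gamma(\cdot,u)$ with $u\in C(\Omega,Q)$.
This is possible because countable dense sets of $u$ and $\gamma$ suffice.

\begin{proposition}\label{prop:maps}
For generic $x\in P$ and every $\varepsilon>0$ there are $m,q\geq1$ with the following property.
For $t=0$ and for $t=1/(2q)$ there is a monotone factor map $e:Y^x\to Y^{x'}$, where $x'=x^{m,t}$, such that $\|e-\id\|<\varepsilon$ and
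\[
\tau(x,u\circ e)=\tau(x',u)\quad\text{for all }u\in C(Y^{x'},Q).
\]
\end{proposition}

\begin{proof}
For $n>m$ define $g_n=g_n^{m,t}\in G$ by
\[
g_n(a)=(a_1,\dots,a_m,a_n+t,a_{m+1},\dots,a_{n-1},a_{n+1},\dots).
\]
Then $g_n\to\iota_{m,t}$ pointwise, so $g_n^{-1}g_{n'}\to1$ as $n,n'\to\infty$.
Also $g_n^{m,t}\to1$ as $m\to\infty$ and $t\to0$, uniformly in $n$.
By Lemma \ref{lem:open}, for generic $x$ the points $x$, $xg_n^{m,t}$, and $x^{m,t}$ lie in $P_1$ for all $m<n$ and all rational $t$.

Take a rational $0<\delta<\varepsilon/3$ and $U$ with $x\in P(\delta,U)$.
For large $m$ and $q$, for both values of $t$, and for all $n>m$, we have $g_n\in U$ and $x_n=xg_n\in P(\delta,U)$.
By Lemma \ref{lem:cont}, $\Delta(x,x_n)<2\delta$.
Since $x_n\to x'\in P_1$, the same lemma, applied to the sets $P(\delta',U')$ containing $x'$, shows that $(x_n)$ is $\Delta$-Cauchy.

Passing to a subsequence and composing conjugacies, we obtain $\Phi_n\in\Iso(x,x_n)$ converging uniformly to a map $e$ with $\|e-\id\|\leq3\delta$.
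This map is equivariant and has image $\lim Y^{x_n}=Y^{x'}$.
For $u\in C(\Omega,Q)$ and each of our functions $\Pi$, equation (\ref{eq:inv}) gives
\begin{equation}\label{eq:elem}
\Pi(x,u\circ e)=\lim_n\Pi(x,u\circ\Phi_n)=\lim_n\Pi(x_n,u)=\Pi(x',u).
\end{equation}
By Tietze's theorem this covers every $u\in C(Y^{x'},Q)$.

Suppose that $e$ is not monotone, and write $A=Y^{x'}$.
By Fact \ref{fact:ext}(3), the largest isometric extension of $A$ in $Y^x$ has a disconnected fibre $K/L$.
Then $L$ lies in a proper open subgroup of $K$.
So $e$ factors as $Y^x\to A'\to A$, where $p:A'\to A$ is an isometric extension with finite fibres of more than one point.
Embed $A'$ in $Q$, and let $c>0$ be a lower bound for the distance between distinct points of a fibre.

Let $\gamma$ be the distance, in the maximum metric of $Q^3$, to the set
\[
\{(p(a'),a',Ta'):a'\in A'\}.
\]
The factor map $Y^x\to A'$ shows that $\Pi_\gamma(x,e)=0$.
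By (\ref{eq:elem}), $\Pi_\gamma(x',\id)=0$.
Hence there is $w\in C(A,Q)$ for which $(a,w(a),w(Ta))$ is uniformly as close to this set as we please.
As $p$ is open, its fibres vary continuously.
For a suitable $w$, every $a\in A$ therefore has a point $s(a)\in p^{-1}(a)$ with
\[
\|s(a)-w(a)\|\leq c/3\quad\text{and}\quad\|Ts(a)-w(Ta)\|\leq c/3 .
\]
The first inequality determines $s(a)$ and shows that $s$ has a closed graph.
The second gives $Ts(a)=s(Ta)$.
Thus $s(A)$ is a proper closed invariant subset of the minimal flow $A'$, which is impossible.
\end{proof}

\begin{proposition}\label{prop:sep}
The map $F:x\mapsto\tau(x,\id)\in\ell^\infty$ is norm continuous on a comeagre subset of $P$.
\end{proposition}

\begin{proof}
Let $(u_i)$ be dense in $C(\Omega,Q)$, and let $\Sigma$ be given by Lemma \ref{lem:chain} for the maps $F_i=\tau(\cdot,u_i)$, extended by zero outside $P_0$.
By Lemma \ref{lem:open}, for generic $x$ all the pairs $(x^{m,0},x^{m,1/(2q)})$ satisfy (\ref{eq:chain}).
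Fix such an $x$ for which Proposition \ref{prop:maps} also holds, and let $\varepsilon>0$.
We obtain $y=x^{m,0}$, $y'=x^{m,1/(2q)}$, and monotone factor maps
\[
e:Y^x\to A=Y^y,\qquad e':Y^x\to B=Y^{y'}.
\]

The minimal set $J=(e,e')(Y^x)$ has monotone projections, because their fibres are images of fibres of $e$ and $e'$.
By Proposition \ref{prop:join}, $J=A\times_CB$ for factor maps $\alpha:A\to C$ and $\beta:B\to C$.
Every $(a,b)\in J$ satisfies $\|a-b\|<2\varepsilon$, so the fibres of $\alpha$ have diameter at most $4\varepsilon$.
Averaging over these fibres as in Fact \ref{fact:ext} gives a continuous map
\[
v:C\to Q,\qquad v(c)=\int a\,d\mu_c(a),
\]
with $\|v\circ\alpha\circ e-\id\|\leq5\varepsilon$.
Since $\alpha\circ e=\beta\circ e'$, we have
\[
\tau(x,v\circ\alpha\circ e)=\tau(y,v\circ\alpha)=\tau(y',v\circ\beta).
\]

Call this vector $s$.
It is a norm limit of vectors $F_i(y)$ and also of vectors $F_j(y')$.
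As $q$ is fixed, (\ref{eq:chain}) gives $s\in\Sigma$.
Hence $\dist(F(x),\Sigma)\leq5\varepsilon$.
Since $\varepsilon$ was arbitrary, $F(x)\in\Sigma$ for generic $x$.
Closed balls of $\ell^\infty$ are closed in the product topology, so $F$ is generically a Baire measurable map into the separable metric space $\Sigma$.
Such a map is continuous on a comeagre set.
\end{proof}

It remains to turn this continuity into conjugacies, by a back-and-forth argument.

\begin{proof}[Proof of the Main Theorem]
Let $P'\subset P_1$ be a comeagre set on which $F$ is norm continuous.
Let $P_2$ be the comeagre set of those $x\in P'$ with $xg\in P'$ for generic $g\in G$.
For $x\in P_2$ we then have $xg\in P_2$ for generic $g$.
Put
\[
B(x,\varepsilon)=\{y\in xG\cap P_2:\Delta(x,y)<\varepsilon\}.
\]

We claim that for $x\in P_2$ and $0<\varepsilon<1$ the set $B(x,\varepsilon)$ is dense in a neighbourhood of $x$.
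Choose an open $O\ni x$ with $\|F(y)-F(x)\|_\infty<\varepsilon$ for $y\in O\cap P_2$.
Let $O'\subset O$ be a non-empty basic open set, and take $y\in O'\cap P_2$.
For every rational $\delta>0$ the point $y$ lies in some $P(\delta,U)$, so $\tau_{O'}(y,\id)=0$.
Therefore $\tau_{O'}(x,\id)<\varepsilon$.
Thus $xg\in O'$ and $\Delta(x,xg)<\varepsilon$ for a non-meagre set of $g$, and some such $xg$ lies in $P_2$.
This proves the claim.

Fix $x_0\in P_2$ and an open $O_0\ni x_0$ in which $B(x_0,\varepsilon_0)$ is dense, where $\varepsilon_0=1/2$.
We show that $X^{x_0}$ is conjugate to $X^{y_0}$ for every $y_0\in O_0\cap P_2$.
Suppose that $B(x_n,\varepsilon_n)$ is dense in an open set $O_n$ containing $x_n$ and $y_n$.
Choose a small $\varepsilon'_n$ and an open set $O_n'$ with $y_n\in O_n'\subset O_n$ in which $B(y_n,\varepsilon_n')$ is dense.
Pick $x_{n+1}\in B(x_n,\varepsilon_n)\cap O_n'$.
Then choose a small $\varepsilon_{n+1}$ and an open set $O_{n+1}$ with $x_{n+1}\in O_{n+1}\subset O_n'$ in which $B(x_{n+1},\varepsilon_{n+1})$ is dense.
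Pick $y_{n+1}\in B(y_n,\varepsilon_n')\cap O_{n+1}$.
By continuity on $P_1$, we can take $O_{n+1}$ so small that the Hausdorff distance between $X^{x_{n+1}}$ and $X^{y_{n+1}}$ is less than $2^{-n}$.

Composing the conjugacies that witness these steps and projecting by $\pi$, we get conjugacies $\phi_n:X^{x_0}\to X^{x_n}$ and $\psi_n:X^{y_0}\to X^{y_n}$.
For $n\geq1$ the number $\varepsilon_n$ is chosen after $\phi_n$ is known, and $\pi$ is uniformly continuous.
So we may make $\phi_{n+1}$ as close to $\phi_n$ as we wish.
Take $0<\rho_n<2^{-n}$ such that $\phi_n$ sends points at distance at least $1/n$ to points at distance at least $3\rho_n$.
We require the distances between all later successive maps to sum to less than $\rho_n$.
Then $\phi_n$ converges uniformly to an injective equivariant map.
We arrange the same for $\psi_n$.

The two limits have the same image $\lim X^{x_n}=\lim X^{y_n}$.
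Hence $X^{x_0}$ and $X^{y_0}$ are conjugate.
The set $O_0\cap P_2$ is non-meagre, so by Lemma \ref{lem:open} it meets more than one orbit.
Thus $x\mapsto X^x$ is not a reduction.
\end{proof}

\begin{proof}[Proof of the Corollary]
By Example \ref{ex:graph}, graph isomorphism reduces to conjugacy of distal minimal flows.
By Example \ref{ex:sum} there is no reduction in the other direction.
The flows in both examples are towers of at most three isometric extensions, so they have height at most three.
Conjugacy of minimal flows reduces to the complete orbit equivalence relation \cite{D2}.
If the latter reduced to conjugacy of distal minimal flows, then so would the orbit relation of $G$ on $P$, contrary to the Main Theorem.
\end{proof}

\end{document}
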